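# Spectral determinants of quantum mirror curves of arbitrary order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Grassi–Hatsuda–Mariño and Codesido–Grassi–Mariño formula for the spectral determinant of a quantized mirror curve, for almost every real Planck's constant and every Newton polygon whose edges are vertical or have integer slopes. Both the genus of the curve and the order of the difference operator are arbitrary, and every lattice polygon lies inside one of this class. The formula holds near large radius as an identity between convergent series.

## 1. Introduction

The genus expansion of the topological string diverges, and one would like to know the function behind it. For toric Calabi–Yau threefolds a candidate comes from quantum mechanics. The mirror curve is given by a Laurent polynomial with Newton polygon $\mathsf P$. Its Weyl quantization is a difference operator in $L^2(\mathbb R)$, whose Fredholm determinant $\Xi$ is an entire function of the $g$ interior coefficients $\kappa=e^\mu$. It was conjectured in [GHM] for $g=1$, and in [CGM] in general, that
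$$\Xi(\kappa)=\sum_{n\in\mathbb Z^g}\exp J(\mu+2\pi i n).\tag{1}$$
Here $J$ combines the Nekrasov–Shatashvili free energy at $\hbar$ with the ordinary free energy at string coupling $4\pi^2/\hbar$.

Trace class properties were established in [KM, LST]. Motivated by (1), Kashaev and Sergeev [KS] found spectral equations for local $\mathbb P^1\times\mathbb P^1$ at complex $\hbar$ and at $\hbar=2\pi$. Consequences of (1) at $\hbar=2\pi$ are proved in [DKS]. A four-dimensional limit of (1) is treated in [BGT] and, assuming the Kyiv formula, in [GGH]. Formal results on quantum curves of genus one appear in [GZ]. We know of no published proof of (1) at generic $\hbar$.

Call $\mathsf P$ *admissible* if, in some basis of the lattice, each edge is vertical or has integer slope. In this paper we prove (1) for all admissible polygons and all Diophantine $\hbar/2\pi$. These are the geometries that engineer linear quiver gauge theories. They include all rectangles, which give the orbifolds of the conifold by $\mathbb Z_M\times\mathbb Z_N$. They also include the triangles of $\mathbb C^3/(\mathbb Z_N\times\mathbb Z_N)$, whose mirror curves are plane curves of degree $N$. We do not treat rational or Liouville $\hbar/2\pi$, or non-admissible polygons such as that of local $\mathbb P^2$. We do not evaluate the additive constant in $J$.

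We first construct Floquet solutions, in the spirit of [Gu, KT, BKP]. For real $\hbar$ their poles fill vertical lines densely. Cancellation of poles is the quantization principle of [S, KS]. We cancel the poles away from the spectrum, by a modular dual Riemann–Hilbert problem of the discrete type studied in [Bo], and obtain the resolvent. The variation of $\log\Xi$ then splits in two. One part is a Malgrange form [Be]. Its tau function expands into Nekrasov sums by the mechanism of [GL], whose $q$-analogues are studied in [Ga, DR]. The other part is a quadratic functional, which we evaluate with the Dyson–Schwinger equations of [N2, NPS].

Section 2 states the result. Sections 3 and 4 construct the Floquet solutions and the resolvent. Section 5 splits the variation, and Sections 6 and 7 identify its two parts.

## 2. Background and statement of the result

**Conventions.** Let $b>0$, $\hbar=2\pi b^2$, $\omega=ib$, $\tilde\omega=i/b$, $u=e^{2\pi bx}$, and
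$$\operatorname{sh}x=2\sinh\pi bx,\quad \operatorname{ch}x=2\cosh\pi bx,\quad \operatorname{th}=\operatorname{ch}'/\operatorname{ch},\quad \operatorname{cth}=\operatorname{sh}'/\operatorname{sh}.$$
A tilde means that $b$ is replaced by $1/b$. We write
$$f^{[s]}(x)=f(x+s\omega/2),\quad vf=f^{[2]},\quad \Delta f=f^{[2]}-f,\quad \nabla f=f^{[1]}-f^{[-1]}.$$
*Periodic* means $\tilde\omega$-periodic. *At infinity* means $\operatorname{Re}x\to\pm\infty$ with $\operatorname{Im}x$ bounded. The leading Laurent coefficient of $f$ at $x$ is $\operatorname{lc}_xf$.

We assume that $b^2$ is Diophantine: $|\sin\pi b^2k|\ge ck^{-p}$ for all $k\ge1$. Then $b^{-2}$ is Diophantine too. Euler's identity $\sum z^m/(q;q)_m=\exp\sum z^k/(k(1-q^k))$ gives
$$\prod_{k=1}^m|\sin\pi b^{\pm2}k|^{-1}\le C^m.\tag{2}$$

We use the hyperbolic gamma function $S$ of [R]. It is meromorphic, with $\tilde S=S$, $S^{[1]}/S^{[-1]}=\operatorname{ch}$ and $S(x)S(-x)=1$. Its zeros are simple and lie at $(k+\frac12)\omega+(k'+\frac12)\tilde\omega$ for $k,k'\ge0$. At infinity, $\log S(x)=\mp i\pi x^2/2+\text{const}$ up to exponentially small terms.

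### 2.1. The spectral determinant

Let the origin be an interior point of $\mathsf P$. For $\ell=(r,m)\in\mathbb R^2$ let $w_\ell=e^{2\pi b(m\mathbf x-r\mathbf p)}$, where $\mathbf p=\partial/2\pi i$. The quantum curve is
$$O(\kappa)=\sum_{\ell\in\mathsf P\cap\mathbb Z^2}\kappa_\ell w_\ell=\sum_{r=L}^RT_r^{[r]}v^r,\qquad T_r=\sum_m\kappa_{(r,m)}u^m.\tag{3}$$
It is defined by the form $\sum\kappa_\ell\|w_{\ell/2}f\|^2$. The boundary coefficients are positive and fixed, and $O_0$ is the sum of the boundary terms. Let $\mathcal D$ be the space of entire functions that decay faster than any exponential in every horizontal strip.

**Lemma 1.** *The space $\mathcal D$ is a core for each $w_\ell$ and for the form. We have $O_0\ge c>0$, and $B_\ell=w_{\ell/2}O_0^{-1/2}$ is Hilbert–Schmidt for interior $\ell$.*

*Proof.* The operators $e^{-\varepsilon\mathbf p^2}e^{-\varepsilon\mathbf x^2}$ map $L^2$ into $\mathcal D$. Commuting them with $w_\ell$ shifts $\mathbf x$ and $\mathbf p$ by constants, and the shifted operators still tend strongly to $1$. This proves the first claim.

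On $\mathcal D$, the function $\ell\mapsto\|w_{\ell/2}f\|$ is logarithmically convex by the Cauchy–Schwarz inequality. It is therefore at most $C\|O_0^{1/2}f\|$ on $\mathsf P$. Using points near an interior $\ell$, we see that $(\mathbf x^2+\mathbf p^2)B_\ell$ is bounded. Finally, $(\mathbf x^2+\mathbf p^2)^{-1}$ is Hilbert–Schmidt. ∎

The spectral determinant of [CGM], in symmetric form, is
$$\Xi(\kappa)=\det\Big(1+\sum_{\ell\text{ interior}}\kappa_\ell B_\ell^*B_\ell\Big).\tag{4}$$

### 2.2. Large radius parameters

From now on $\mathsf P$ is admissible. Its *columns* $r=L,\dots,R$ are lattice segments $[\gamma_r-N_r/2,\gamma_r+N_r/2]$. We call $L$ and $R$ *outer* and the others *inner*. Put
$$D_r(x)=e^{2\pi b(\nu_r+\gamma_rx)}\prod_{j=1}^{N_r}\operatorname{ch}(x-a_{rj}),\qquad h_r(x)=\nu_r+\gamma_rx+\tfrac12\sum_j|x-\operatorname{Re}a_{rj}|.\tag{5}$$
The *masses* $\nu_r$, $\sum_ja_{rj}$, $a_{Lj}$, $a_{Rj}$ are real. The remaining $g$ parameters are complex.

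The masses fix the boundary coefficients as follows. We take $T_L=D_L$ and $T_R=D_R$. Along an upper (lower) edge from column $r_0$ to column $r_1$, the highest (lowest) coefficients $t_r$ of $T_r$ and $d_r$ of $D_r$ satisfy
$$\sum_{r=r_0}^{r_1}t_ry^{r-r_0}=d_{r_0}\prod_{r_0<l\le r_1}(1+yd_l/d_{l-1}).\tag{6}$$

The *large radius domain* is given by
$$2h_r-h_{r-1}-h_{r+1}>\Lambda\ \text{ on }\mathbb R,\qquad |\operatorname{Re}(a_{rj}-a_{r'j'})|>1,\tag{7}$$
for inner $r$, $|r-r'|\le1$ and $(r,j)\ne(r',j')$. These inequalities hold when all Kähler parameters are large, for any toric resolution whose triangulation contains the columns. A *chamber* is a connected component of (7) at fixed masses. It is convex, and it is invariant under translation by $\tilde\omega\mathsf Q$, where
$$\mathsf Q=\Big\{(q_{rj})_{r\text{ inner}}:\ q_{rj}\in\mathbb Z,\ \sum_jq_{rj}=0\Big\}\cong\mathbb Z^g.$$

### 2.3. The grand potential

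Let $\lambda=(\lambda_{rj})$ be a family of partitions attached to the inner columns, and let $\epsilon_\pm=(\epsilon_1\pm\epsilon_2)/2$. The box $(s,s')$ of $\lambda_{rj}$ has position $\phi=a_{rj}+\frac{\tilde\omega}2+(s-\frac12)\epsilon_1+(s'-\frac12)\epsilon_2$. Write $\lambda_r$ for the positions in column $r$, and set
$$Y_r^\lambda(x)=D_r(x)\prod_{\phi\in\lambda_r}\sigma(x-\phi),\qquad \sigma(x)=\frac{\operatorname{sh}(x+\epsilon_-)\operatorname{sh}(x-\epsilon_-)}{\operatorname{sh}(x+\epsilon_+)\operatorname{sh}(x-\epsilon_+)}.\tag{8}$$
For inner $r$, this function has simple zeros at $\phi-\epsilon_+$ for addable boxes and simple poles at $\phi+\epsilon_+$ for removable ones.

Nekrasov's weights [N1, N2] are determined by $Z_\emptyset=1$ and the following rule. If $\lambda'$ is $\lambda$ with a box $\phi$ added in column $r$, then
$$Z_{\lambda'}Y_r^{\lambda'}(x+\epsilon_+)+Z_\lambda\frac{Y_{r-1}^\lambda(x)Y_{r+1}^\lambda(x)}{Y_r^\lambda(x-\epsilon_+)}\quad\text{is regular at }x=\phi.\tag{9}$$
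Explicitly, up to a power of $i$ and with $t=\phi-\phi'$,
$$Z_\lambda=\prod_r\ \prod_{\phi\in\lambda_r}\frac{D_{r-1}(\phi)D_{r+1}(\phi)}{D_r(\phi+\epsilon_+)D_r(\phi-\epsilon_+)}\prod_{\phi,\phi'\in\lambda_r}\frac{\operatorname{sh}t\,\operatorname{sh}(t+2\epsilon_+)}{\operatorname{sh}(t+\epsilon_1)\operatorname{sh}(t+\epsilon_2)}\prod_{\phi\in\lambda_r,\,\phi'\in\lambda_{r+1}}\sigma(t).\tag{10}$$
Identically vanishing factors $\operatorname{sh}$ and $\operatorname{ch}$ are deleted. There are equally many of them in the numerator and in the denominator.

Let $Z(\epsilon_1,\epsilon_2)=\sum Z_\lambda$, and let $\langle\cdot\rangle$ be the normalized average. All series are arranged by the total number of boxes. By Lemma 6 below, the limits
$$\mathcal W=\lim_{\epsilon_2\to0}\epsilon_2\log Z,\qquad Y_r=\lim_{\epsilon_2\to0}\langle Y_r^\lambda\rangle\big|_{\epsilon_1=-\omega}$$
exist term by term.

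The function
$$\Upsilon(x)=\frac{\pi b}6x^3+\frac{\pi b}{24}(b^2+2b^{-2})x+\frac18\int_{\mathbb R+i0}\frac{e^{2\pi itx}\,dt}{t\sinh(\pi bt)\sinh^2(\pi t/b)}\tag{11}$$
is even, because the polynomial is half the contribution of the pole at $t=0$. It is holomorphic for $|\operatorname{Im}x|<b/2+1/b$ and extends to $\operatorname{Re}x\neq0$.

Define $\mathsf C_{rr}f=f^{[1]}+f^{[-1]}$, $\mathsf C_{r,r\pm1}f=-f$, and $\mathsf C_{rr'}=0$ otherwise. For inner $r$ let $\hat\nu_r=2\nu_r-\nu_{r-1}-\nu_{r+1}$, define $\hat\gamma_r$ likewise, and put $\Theta_r(x)=\pi b(\hat\nu_rx^2+\hat\gamma_rx^3/3)$. Set
$$J^{\rm pert}=\sum_{r\text{ inner},\,j}\Theta_r(a_{rj})+\frac12\sum_{r,j,r',j'}(\mathsf C_{rr'}\Upsilon)(a_{rj}-a_{r'j'}),\tag{12}$$
$$J_0=J^{\rm pert}-\omega\,(\mathcal E-1)\mathcal W\big|_{\epsilon_1=-\omega},\qquad J=J_0+\log\tilde Z(\tilde\omega,-\tilde\omega-\omega),\tag{13}$$
where $\mathcal E=\sum a_{rj}\partial_{a_{rj}}+\sum\nu_r\partial_{\nu_r}+\epsilon_1\partial_{\epsilon_1}$.

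The inverse quantum mirror map $a\mapsto\kappa(a)$ is given by the $q$-characters, or Wilson loops, of [NPS]:
$$\bar O:=\sum_r(-1)^rT_r^{[r]}v^r=(-1)^RD_R^{[R]}(v-y_R)\cdots(v-y_{L+1})v^L,\qquad y_l=\frac{Y_{l-1}^{[l-1]}}{Y_l^{[l]}}.\tag{14}$$

### 2.4. Statement of the result

**Theorem 1.** *Let $\mathsf P$ be admissible, let $b^2$ be Diophantine, and let $\Lambda$ be large enough in terms of $\mathsf P$ and $b$. In every chamber, the series $J(a)$ and $\kappa(a)$ converge to holomorphic functions, and*
$$\Xi(\kappa(a))=e^{A}\sum_{q\in\mathsf Q}\exp J(a+\tilde\omega q).\tag{15}$$
*The sum converges absolutely, and $A$ is constant on the chamber.*

**Remark 1.** Formula (13) is the grand potential of [GHM, CGM], with the refined string partition function written in Nekrasov's form [IKV, BPTY]. The dictionary, which the proof does not use, is as follows.

- The Kähler parameters $t$ are $2\pi b$ times linear forms in $a$ and $\nu$. The shifts by $\tilde\omega\mathsf Q$ are the shifts of $\mu$ in (1).
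- With $F^{\rm NS}=-2\pi\omega\mathcal W$, the second term of $J_0$ is $\frac1{2\pi}(t\,\partial_t+\hbar\,\partial_\hbar-1)F^{\rm NS}$.
- $\tilde Z(\tilde\omega,-\tilde\omega)$ is the unrefined partition function with coupling $4\pi^2/\hbar$ and Kähler parameters $2\pi t/\hbar$. The extra shift by $\omega$ multiplies the $k$-fold cover of a state of spin $(j_L,j_R)$ by $(-1)^{k(2j_L+2j_R+1)}$. This is the $B$-field.
- $J^{\rm pert}$ consists of the classical polynomial and the same two contributions for the curves of instanton number zero. They come from the two series of poles in (11).

## 3. The main functional equation

We construct the equation $\bar OQ=0$ together with its solutions. Agreement with (14) is proved in Lemma 7. Until the last step of the proof we assume that all $\operatorname{Re}a_{rj}$ are distinct.

### 3.1. Functions with dense poles

The *nodes* are the points
$$x_{rj}(n,k)=a_{rj}+n\tilde\omega+(k+r/2)\omega,\qquad n\in\mathbb Z+\tfrac12,\quad k\in\mathbb Z.$$
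The *height* of a node is $1+|n|+|k|$. A *row* $\alpha=(r,j,n)$ is the set of nodes obtained by varying $k$, and $x_\alpha$ is its node with $k=0$. The nodes lie on finitely many vertical lines.

Let $\mathcal M$ be the following space of functions, defined off these lines. In each bounded open set, such a function is a holomorphic function plus a sum of principal parts at the nodes. The principal parts have bounded order, and their coefficients decay faster than any power of the height.

**Lemma 2.** *The space $\mathcal M$ is an algebra, stable under $\partial$ and $v^{\pm1}$. At each node $x_0$, an element $f$ has an asymptotic Laurent expansion of $f(x_0+t)$ as real $t\to0$. If these expansions are regular at all nodes of a line, then $f$ is holomorphic across that line. The residue theorem holds for rectangles with generic sides. If $f$ is periodic, its Laurent coefficients at $x_{rj}(n,k)$ grow at most polynomially in $k$, and the polar ones decay rapidly.*

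*Proof.* Distinct nodes of heights $H,H'$ are at least $c(HH')^{-p}$ apart. Decomposing a product of principal parts into partial fractions therefore costs only powers of the heights. For nodes $x_0,x_1$ on one line we have $|x_0+t-x_1|\ge|x_0-x_1|$, so the expansion can be computed termwise.

By the Borel–Cantelli lemma, almost every horizontal line stays at distance at least $cH^{-3}$ from the nodes of height $H$. On such a line we may integrate termwise. For periodic $f$, translate the node into a fixed bounded set, where its height is comparable to $1+|k|$. ∎

### 3.2. The Floquet solutions

For $L<l\le R$, and for inner $r$ in (17), define
$$S_r=e^{-2\pi i(\nu_rx+\gamma_rx^2/2)}\prod_jS(x-a_{rj}),\qquad E_l=\frac{S_{l-1}^{[-l]}}{S_l^{[1-l]}},\qquad E_l^*=\frac{S_l^{[l-1]}}{S_{l-1}^{[l]}},\tag{16}$$
$$\Phi_r=\frac{E_r}{E_{r+1}}=\Big(\frac{S_{r-1}S_{r+1}}{S_r^{[1]}S_r^{[-1]}}\Big)^{[-r]},\qquad \chi_r=\frac{\Phi_r^{[2]}}{\Phi_r}=\Big(\frac{D_{r-1}D_{r+1}}{D_r^{[1]}D_r^{[-1]}}\Big)^{[1-r]}.\tag{17}$$
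For real $a$, bounded real $s$, and real $x$ away from the $a_{rj}$, we have
$$|S_r(x+is)|\asymp e^{2\pi sh_r(x)}.\tag{18}$$
For an inner row $\alpha=(r,j,n)$, put $(s_\alpha,t_\alpha)=(r,r+1)$ if $n>0$ and $(s_\alpha,t_\alpha)=(r+1,r)$ if $n<0$. Let $\eta=e^{-\pi b\Lambda}$.

**Lemma 3.** *There are periodic functions $K_l\in\mathcal M$ and numbers $c_\alpha\ne0$, holomorphic in $a$, with the following properties.*

*(i) $K_l$ is holomorphic on the outer lines and at $u=0,\infty$. It equals $1+O(\eta)$ at any fixed distance from the inner lines.*

*(ii) Put $Q_l=E_lK_l$. At each node of an inner row $\alpha$, the function $Q_{s_\alpha}$ has at most a simple pole, the other $Q_l$ are regular, and*
$$\operatorname{Res}Q_{s_\alpha}=c_\alpha Q_{t_\alpha}.\tag{19}$$

*(iii) $|c_\alpha|\le C_a(Ce^{-2\pi\Lambda/b})^{|n|}$. Here $C$ depends only on $\mathsf P$ and $b$, while $C_a$ is locally bounded and equals $1$ for real $a$.*

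*Proof.* We seek
$$K_l=1+\sum_{j,\,k<0}\zeta_{ljk}\operatorname{cth}\big(x-x_{lj}(\tfrac12,k)\big)+\sum_{j,\,k>0}\zeta_{l-1,j,k}\operatorname{cth}\big(x-x_{l-1,j}(\tfrac12,k)\big),$$
with $\zeta=0$ in the outer columns. On a row $(r,j,n)$ with $n>0$, the function $E_r$ has poles for $k\ge0$ and $E_{r+1}$ has zeros for $k>0$. For $n<0$, the function $E_r$ has zeros for $k<0$ and $E_{r+1}$ has poles for $k\le0$. So the pole orders are as stated.

Fix $(r,j)$, and let $x_k=x_{rj}(\frac12,k)$ and $\rho_k=\operatorname{lc}_{x_k}\Phi_r$. At $x_0$, condition (19) says that $c_\alpha=\rho_0\xi$, where $\xi=K_r(x_0)/K_{r+1}(x_0)$. On the rest of this row it becomes
$$\zeta_{rjk}=\frac{\rho_0}{\rho_k}\,\xi\,K_{r+1}(x_k)\quad(k<0),\qquad \zeta_{rjk}=\frac{\rho_k}{\rho_0}\,\xi^{-1}K_r(x_k)\quad(k>0).\tag{20}$$
Since $\rho_{k+1}/\rho_k=\operatorname{lc}_{x_k}\chi_r$, both ratios in (20) are at most $(C\eta^2)^{|k|}$ in modulus, by (2) and (7).

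On the unit ball of the norm $\sup\eta^{-|k|}|\zeta_{rjk}|$, the values of $K$ in (20) are $1+O(\eta(1+|k|)^p)$. Thus (20) maps this ball holomorphically into a ball of radius $O(\eta)$. It is a contraction on the ball of radius $\frac12$. Its fixed point gives (i), and (19) for $n=\frac12$.

The ratio $Q_l(x+\tilde\omega)/Q_l(x)$ is $\omega$-periodic. It is regular and nonzero on the rows of column $r$, except when $n=-\frac12$. There it has a simple pole for $l=r$ and a simple zero for $l=r+1$. Hence (19) propagates to all $n$, with
$$c_\alpha=\theta_\alpha^{\operatorname{sgn}n},\qquad\theta_\alpha=\xi\operatorname{lc}_{x_\alpha}\Phi_r.\tag{21}$$
Consecutive $\theta_\alpha$ are related through
$$\frac{\Phi_r(x+\tilde\omega)}{\Phi_r(x)}=\frac{\tilde D_{r-1}\tilde D_{r+1}}{(\tilde D_r^{[1]})^2}\Big(x-\frac{r\omega}2+\frac{\tilde\omega}2\Big).\tag{22}$$
Let $t>\Lambda$ be the value of $2h_r-h_{r-1}-h_{r+1}$ at $\operatorname{Re}a_{rj}$. By (2), a product of $m$ consecutive ratios, starting next to $n=\pm\frac12$, is at most $(Ce^{-2\pi t/b})^m$. For real $a$, formulas (18) and (22) give $|c_\alpha|\asymp e^{-\pi t/b}$ at $n=\pm\frac12$. This proves (iii). ∎

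Replacing $D_r$ by $z^{r^2/2}D_r$ multiplies each $\chi_r$ by $z$, and $Z_\lambda$ by $z^{|\lambda|}$. The estimates for (20) are uniform in $|z|\le2$, and they allow complex masses. Also $\zeta_{rjk}=O(z^{|k|})$, so the Taylor coefficients of $K_l$ in $z$ are rational in $u$.

### 3.3. Wronskians

For $l_1<\dots<l_m$ and integers $t_1<\dots<t_m$, write
$$\det\big(Q_{l_i}^{[2t_j]}\big)=F\prod_iE_{l_i}^{[2t_i]}.$$
We call $F$ a *normalized minor*. Creating an inversion multiplies a term of the determinant by shifts of the $\chi_r$. Hence $F$ is $\prod K_{l_i}^{[2t_i]}$ plus products of shifts of $K$'s with at least one shift of a $\chi_r$. In particular, $F\in\mathcal M$ is periodic and has property (i) of Lemma 3.

For example,
$$W_r:=\det\big(Q_l^{[2t]}\big)_{L<l\le r,\ L\le t<r}=\frac{S_L^{[L-1]}}{P_r^{[r-1]}},\qquad P_r=\frac{S_r}{F_r},\tag{23}$$
where $F_r^{[r-1]}$ is a normalized minor and $F_L=1$.

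Let $Q$ be the column vector $(Q_l)$, and let $\mathbf Q=(Q^{[2L]},\dots,Q^{[2R-2]})$. With matrix units $e_{st}$, put
$$\Omega(x)=\frac{2\pi/b}{e^{2\pi x/b}-1},\qquad M_\alpha=1+c_\alpha\Omega(x-x_\alpha)e_{s_\alpha t_\alpha}.$$
The matrix $M_\alpha$ is $\omega$-periodic and has determinant $1$. Condition (19) says that $M_\alpha^{-1}Q$ is regular on the row $\alpha$.

**Theorem 2.** *The function $F_R$ is a nonzero constant. The vector $Q$ satisfies $\sum_r(-1)^rT_r^{[r]}Q^{[2r]}=0$, where the $T_r$ are Laurent polynomials of the form (3) with the boundary coefficients of Section 2.2. The resulting map $\kappa(a)$ is holomorphic and invariant under $\tilde\omega\mathsf Q$. At real $a$ it is locally invertible and $\operatorname{Re}\kappa_\ell>0$.*

*Proof.* Minors that involve all the $Q_l$ are unchanged by $M_\alpha^{-1}$, so they are regular on the inner lines. Thus $F_R$ is entire, periodic and bounded. It is a constant close to $1$.

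Normalize the equation by $T_R=D_R$. By Cramer's rule, $T_r^{[r]}$ is $D_R^{[R]}/W_R$ times the minor with shifts $\{L,\dots,R\}\setminus\{r\}$. It is therefore regular on the inner lines. The diagonal product telescopes, so $F_RT_r^{[r]}/D_r^{[r]}$ is a normalized minor. Hence $T_r$ is a Laurent polynomial supported on its column, and $T_L=D_L$.

The product $D_r^{[r]}E_l^{[2r]}E_l^*$ equals $1$ for $r=l-1,l$. For other $r$ it is a product of shifts of the $\chi$'s. Its limit at $+\infty$ is $(d_r/d_l)(d_{l-1}/d_l)^{r-l}$ if columns $r,l-1,l$ meet one upper edge, and zero otherwise. So the left side of (6) vanishes at the distinct points $y=-d_{l-1}/d_l$. Induction on the edges, starting from $t_L=d_L$, gives (6). The lower edges are treated in the same way.

The system (20) depends only on the $D_r$, which gives the invariance. Let $\kappa^0_\ell$ be the coefficients of the $D_r$. Cauchy's formula, on a vertical line where the monomial $\ell$ dominates, gives
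$$\kappa_\ell(a)=\kappa_\ell^0(a)+O(\eta)\,\kappa_\ell^0(\operatorname{Re}a).$$
The construction also works with $\Lambda$ and $1$ halved in (7), so this estimate can be differentiated. At real $a$, the matrix $\partial\log\kappa^0/\partial a$ has a uniformly bounded inverse, by (7) and the Vandermonde formula. The last claims follow. ∎

**Remark 2.** The mean of $\log(Q_l^{[2]}/Q_l)$ over a vertical period equals that of $\log(E_l^{[2]}/E_l)$, which is linear in $a$. So the $a_{rj}$ are the quantum $A$-periods of [ACDKV].

Write $\bar T_r=(-1)^rT_r^{[r]}$, and let $Q^*$ be the first row of $\bar T_L^{-1}\mathbf Q^{-1}$. Then
$$\bar T_LQ^*Q^{[2L]}=1,\qquad Q^*Q^{[2t]}=0\quad(L<t<R),\qquad \bar T_RQ^*Q^{[2R]}=-1.\tag{24}$$
By Cramer's rule, $Q_l^*/E_l^*$ is a constant times a normalized minor. Hence
$$D_r^{[r]}Q_l^{[2r]}Q_l^*\ \text{ is periodic and bounded at infinity.}\tag{25}$$
For real $a$, formula (18) and the concavity of $r\mapsto h_r$ give
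$$Q_l^{[r]},\ Q_l^{*[-r]}=O(e^{-\pi bh_r(x)})\quad\text{as real }x\to\pm\infty.\tag{26}$$

## 4. Cancellation of poles and the resolvent

Index matrices by the inner rows, and write $[\,\cdot\,]$ for an indicator. Let $\mathsf k_{\alpha\beta}=[s_\alpha=t_\beta]\,\Omega(x_\alpha-x_\beta)$ and $\mathsf c=\operatorname{diag}(c_\alpha)$, and put
$$\tau=\det(1+\mathsf{kc}).$$
The entries of $\mathsf k$ grow polynomially. By Lemma 3(iii), those of $\mathsf c^{1/2}\mathsf k\mathsf c^{1/2}$ are absolutely summable, and their sum is small for real $a$. So $\tau$ is holomorphic on the chamber, its expansion in principal minors converges absolutely, and $\tau\ne0$ for real $a$.

In Sections 4 and 5 the point $a$ is real. The symbol $\delta$ denotes a derivative in $a$ at fixed masses.

**Lemma 4.** *There is an $\omega$-periodic matrix $\Gamma$ over $\mathcal M$, with $\det\Gamma=1$, such that $\Gamma M_\alpha$ is regular on each inner row $\alpha$. It is holomorphic on the outer lines and at $\tilde u=0,\infty$. With $\mathcal C=\Gamma^{-1}\partial\Gamma$,*
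$$\delta\log\tau=\sum_\alpha\operatorname{Res}_{x_\alpha}\operatorname{tr}(\mathcal C\,\delta M_\alpha M_\alpha^{-1}).\tag{27}$$

*Proof.* Given a matrix $\Psi_0$ regular on the rows, consider
$$\Psi=\Psi_0-\sum_\beta c_\beta\Omega(x-x_\beta)\,g_\beta e_{t_\beta}^T$$
with column vectors $g_\beta$. All $\Psi M_\alpha$ are regular at $x_\alpha$ exactly when $((1+\mathsf{kc})g)_\alpha=\Psi_0(x_\alpha)e_{s_\alpha}$. For bounded right sides this system has a unique polynomially bounded solution. The choice $\Psi_0=1$ defines $\Gamma$, and $\det\Gamma=1$ by Liouville's theorem.

For $\Psi_0=\Omega(x-y)$, uniqueness gives $\Psi=\Omega(x-y)\Gamma(y)^{-1}\Gamma(x)$. Its entry $(t_\alpha,s_\alpha)$ is
$$H_\alpha(x,y)=-\sum_{\beta,\beta'}[s_\alpha=t_\beta]\,\Omega(x-x_\beta)\,\big(\mathsf c(1+\mathsf{kc})^{-1}\big)_{\beta\beta'}\,[s_{\beta'}=t_\alpha]\,\Omega(x_{\beta'}-y),$$
and $H_\alpha(x,x)=\mathcal C_{t_\alpha s_\alpha}(x)$. Jacobi's formula gives
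$$\frac{\partial\log\tau}{\partial c_\alpha}=H_\alpha(x_\alpha,x_\alpha),\qquad \frac{\partial\log\tau}{\partial x_\alpha}=c_\alpha(\partial_x+\partial_y)H_\alpha(x_\alpha,x_\alpha).$$
These are the coefficients of $\delta c_\alpha$ and $\delta x_\alpha$ in (27). ∎

Put $\psi=\Gamma Q$ and $\psi^*=Q^*\Gamma^{-1}$. On an inner row, $\Gamma\mathbf Q=(\Gamma M_\alpha)(M_\alpha^{-1}\mathbf Q)$ is regular, with determinant $W_R\ne0$. So $\psi$ and $\psi^*$ are meromorphic. Their only poles are those of $E_l$ and $E_l^*$ on the outer lines.

Let $\Sigma=\{Lb/2\le\operatorname{Im}x\le Rb/2\}$. The poles of $\psi$ from column $R$ have $n>0$ and lie above $\Sigma$. Those from column $L$ have $n<0$ and lie below it. Similarly, the poles of $\psi^*$ lie above $-\Sigma$ when $n>0$ and below it when $n<0$.

**Theorem 3.** *The kernel of $O(\kappa(a))^{-1}$ is*
$$G(x,y)=\frac{i\,\psi^*(y)\psi(x)}{2b\sinh(\pi(x-y)/b)}.$$
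*For $\delta=\partial/\partial\kappa_{(r,m)}$,*
$$\delta\log\Xi=-\frac1{2\pi i}\int_{\mathbb R-r\omega/2}\psi^*\,\delta\bar O\,\partial\psi\;dx.\tag{28}$$

*Proof.* The inverse exists because $\operatorname{Re}\kappa_\ell>0$. By (24), $G$ has no pole at $x-y=t\omega$ for $L<t<R$. For $f\in\mathcal D$, the function $Gf$ is therefore holomorphic on $\Sigma$. By (26), $(Gf)^{[r]}=O(e^{-\pi bh_r-\pi|x|/b})$, so $Gf$ lies in the form domain.

By Lemma 1, it remains to show that for $f\in\mathcal D$ and generic real $y$,
$$\sum_r\int_{\mathbb R-r\omega}f(x)\,T_r^{[r]}(x)\,G(x+r\omega,y)\,dx=f(y).$$
The integrands add up to zero. We move all the contours to a common one. It passes below all poles on the lines of column $R$, above all poles on the lines of column $L$, and just below $y$. The only pole crossed is $x=y$ in the term $r=L$. By (24) it contributes $-2\pi i\cdot\frac i{2b}\cdot\frac b\pi f(y)=f(y)$.

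Now $\delta\log\Xi$ is the trace of $B_\ell(1+\sum\kappa B^*B)^{-1}B_\ell^*$, where $\ell=(r,m)$. Testing on $\mathcal D$ and shifting contours, we find that this operator has the continuous kernel
$$e^{\pi bm(x+y)}G(x+r\omega/2,\,y-r\omega/2).$$
The trace of a trace class operator with a continuous kernel is the integral over the diagonal [Br]. This gives (28). ∎

## 5. Variation of the determinant

Fix a generic horizontal line. Call a node *misplaced* if it has $n>0$ and lies below the line, or has $n<0$ and lies above it. Define
$$\int^*f=\int_{\rm line}f\,dx+2\pi i\sum_{\rm misplaced}\operatorname{sgn}(n)\operatorname{Res}f.$$

Call $f$ *tame* if it is a finite sum of terms $f_1\,\partial\log E_l^{[2t]}+f_2$, where $f_1,f_2\in\mathcal M$ are periodic and vanish at $u=0,\infty$. Misplaced nodes satisfy $|n|\le C(1+|k|)$. Only finitely many of them are poles of $\partial\log E_l^{[2t]}$, and its Laurent coefficients there grow polynomially, by the difference equations for $S$.

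By Lemma 2, $\int^*f$ therefore converges absolutely for tame $f$ and does not depend on the line. It is also unchanged under $f\mapsto f^{[s]}$, the nodes being shifted along with $f$. The function
$$I_0=Q^*\,\delta\bar O\,\partial Q$$
is tame, by (25) and because $\delta T_r/D_r$ vanishes at infinity.

**Theorem 4.** $\displaystyle\ \delta\log\Xi=\delta\log\tau-\frac1{2\pi i}\int^*I_0.$

*Proof.* By linearity and Theorem 2 we may take $\delta=\partial/\partial\kappa_{(r,m)}$. Let $\mathcal A=\delta\mathbf Q\,\mathbf Q^{-1}$. The matrix $\Delta\mathcal A$ kills $Q^{[2t]}$ for $L<t<R$. It sends $\bar T_LQ^{[2L]}$ to $-\bar O\,\delta Q=\delta\bar O\,Q$. Hence $\Delta\mathcal A=(\delta\bar O\,Q)Q^*$, and the integrand of (28) is
$$I=I_0+\Delta f,\qquad f=\operatorname{tr}(\mathcal{CA}).$$
We use a generic line close to $\mathbb R-r\omega/2$. Then $I$ has no misplaced poles, so the integral in (28) equals $\int^*I$.

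*Behaviour at infinity.* We have
$$\mathcal A_{ll'}=[l=l']\,\delta\log E_l+f_{ll'}E_l/E_{l'},$$
where $f_{ll'}\in\mathcal M$ is periodic and meromorphic at $u=0,\infty$. By (26), $\Delta\mathcal A$ is bounded at the ends of $\mathbb R-r\omega/2$. The term $\delta\log E_l$ is bounded because $\sum_j\delta a_{rj}=0$. Since $b^2$ is irrational, $\Delta$ preserves the order of a pole at $u=0$ or $\infty$, so $f_{ll}$ is bounded too.

For $l\ne l'$ and $f_{ll'}\neq0$, the ratio $|\mathcal A_{ll'}^{[2]}/\mathcal A_{ll'}|$ stays away from $1$, because the $\chi$'s are small. So $\mathcal A_{ll'}$ and $\mathcal A_{ll'}^{[2]}$ are both bounded at the ends of this line. Moreover $\log|\mathcal A_{ll'}|$ is affine in $\operatorname{Im}x$ up to $O(1)$. As $\mathcal C=O(e^{-2\pi|x|/b})$, the function $f$ decays in the strip between our line and its translate by $\omega$.

*Residues.* This strip contains one node of each row. We apply the residue theorem in the strip and telescope the misplaced residues of $\Delta f$ along each row. The result is
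$$-\frac1{2\pi i}\int^*\Delta f=\sum_{(r,j,n)}\ \lim_{k\to-\operatorname{sgn}(n)\infty}\operatorname{Res}_{x_{rj}(n,k)}f.$$
On an outer row, $f$ is regular at all distant nodes in this direction.

On an inner row write $\mathbf Q=M\mathbf H$, with $M=M_\alpha$ and $\mathbf H$ regular and invertible. Then $\mathcal A=\delta MM^{-1}+M\,\delta\mathbf H\,\mathbf H^{-1}M^{-1}$. Also $M^{-1}\mathcal CM+M^{-1}\partial M$ is regular, by Lemma 4. Therefore
$$\operatorname{Res}f=\operatorname{Res}\operatorname{tr}(\mathcal C\,\delta MM^{-1})+c_\alpha\,\partial\mathcal A_{t_\alpha s_\alpha}.$$
The first term does not depend on $k$. In the second, $\mathcal A_{t_\alpha s_\alpha}=f_{t_\alpha s_\alpha}\Phi_r^{-\operatorname{sgn}n}$. The factor $\Phi_r^{-\operatorname{sgn}n}$ decays exponentially in our limit, by (2) and (17). Its logarithmic derivative and the Laurent coefficients of $f_{t_\alpha s_\alpha}$ grow polynomially. So the second term tends to zero, and (27) completes the proof. ∎

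The function $I_0$ is affine in $\log z$, with coefficients holomorphic in $|z|<2$. All bounds are uniform there, so $\int^*I_0$ can be computed order by order in $z$. We work order by order for the rest of this section and in the next.

Put $U_l=W_l/W_{l-1}$ and $y_l=U_l^{[2]}/U_l$. The operator
$$\mathcal R_l=(v-y_l)\cdots(v-y_{L+1})v^L$$
is the monic operator that kills $Q_{L+1},\dots,Q_l$. We have $U_l=\mathcal R_{l-1}Q_l$ and $\bar O=\bar T_R\mathcal R_R$. The lowest coefficient of $\mathcal R_l$ is $o_l=\pm W_l^{[2]}/W_l$.

**Lemma 5.**
$$\int^*I_0=\sum_{r\text{ inner}}\int^*\delta\log\frac{P_r^{[1]}}{P_r^{[-1]}}\ \partial\log\frac{P_r^{[1]}P_r^{[-1]}}{P_{r-1}P_{r+1}}.\tag{29}$$

*Proof.* Let $\varpi^l$ be the row vector, supported on indices $\le l$, with $\varpi^lQ^{[2t]}=0$ for $L<t<l$ and $\varpi^lQ^{[2l]}=-1$. Then $\varpi^lQ^{[2L]}=1/o_l$ and $\varpi^R=\bar T_RQ^*$. Pairing with $\mathcal R_{l-1}Q$ gives $\varpi^l_lU_l=o_{l-1}/o_l=-1/y_l$. It follows that $(v^{-1}-y_l)\varpi^l$ has vanishing $l$-th component and equals $\varpi^{l-1}$.

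Expand $\delta\bar O$ by the Leibniz rule. Each resulting monomial of $I_0$ is tame. Indeed, $\delta\log y_l$ vanishes at infinity, the ratios $y_l/y_{l'}$ with $l\le l'$ are bounded there, and (25) applies. We may therefore transpose the factors to the left of $\delta y_l$:
$$\int^*I_0=-\sum_l\int^*\delta y_l\;\varpi^l\,\mathcal R_{l-1}\partial Q.$$
Now
$$\varpi^l\,\mathcal R_{l-1}\partial Q=\varpi_l^l\,\partial U_l-\frac{\partial o_{l-1}}{o_l}=-\frac1{y_l}\,\partial\log\frac{W_l}{W_{l-1}^{[2]}}.$$
Substituting (23) and collecting the coefficient of $\delta\log(P_r^{[r+1]}/P_r^{[r-1]})$ gives (29). ∎

## 6. The Nekrasov–Shatashvili limit

Let $\phi_{rjs}=a_{rj}+\frac{\tilde\omega}2+(s-\frac12)\epsilon_1$ for $s\ge1$.

**Lemma 6.** *In each order, $\epsilon_2\log Z$ is holomorphic at $(\epsilon_1,\epsilon_2)=(-\omega,0)$. For $\epsilon_1=-\omega$ the limits*
$$\varrho_r[f]=\lim_{\epsilon_2\to0}\Big\langle\epsilon_2\sum_{\phi\in\lambda_r}f(\phi-\tilde\omega/2)\Big\rangle$$
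*exist. In each order they are finite combinations of derivatives of $f$ at the points $\phi_{rjs}-\tilde\omega/2$. Averages of products of such sums factorize in the limit. Moreover $Y_r=D_r\exp\varrho_r[\nabla\operatorname{th}(x-\cdot)]$, and*
$$Y_r^{[-1]}+Y_{r-1}Y_{r+1}/Y_r^{[1]}\quad\text{is regular at all }\phi_{rjs}.\tag{30}$$

*Proof.* Insert a factor $e^{V_r(\phi)}$ for each box, with $V_r$ holomorphic near the $\phi_{rjs}$. Let $\mathcal W_m[V]$ be the term of order $m$ in $\epsilon_2\log Z[V]$. Its Laurent coefficients in $\epsilon_2$ are polynomials in jets of $e^V$, homogeneous of degree $m$. By (9),
$$\Big\langle Y_r^\lambda(x+\epsilon_+)+e^{V_r(x)}\frac{Y^\lambda_{r-1}(x)Y^\lambda_{r+1}(x)}{Y^\lambda_r(x-\epsilon_+)}\Big\rangle_V\tag{31}$$
is holomorphic in small discs around the $\phi_{rjs}$. For $x$ on their boundaries, inserting a factor $Y^\lambda$ changes $V$ by $O(\epsilon_2)$, since
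$$\log\sigma(x+\epsilon_+)=\epsilon_2\big(\operatorname{cth}x-\operatorname{cth}(x+\epsilon_1)\big)+O(\epsilon_2^2).$$

Suppose that $m$ is the first order at which some $\mathcal W_m[V]$ has a pole. Let $d$ be the maximal order of this pole and $\mathcal U[V]$ its coefficient. Multiply the term of order $m$ in (31) by $\epsilon_2^d$ and let $\epsilon_2\to0$. All contributions of lower orders disappear. So
$$D_r(x+\epsilon_1/2)\ \dot{\mathcal U}_r\big[\operatorname{cth}(x-\cdot)-\operatorname{cth}(x+\epsilon_1-\cdot)\big]$$
is regular in the discs, where $\dot{\mathcal U}_r$ is the derivative with respect to $V_r$.

If $\dot{\mathcal U}_r\ne0$, this function has a pole at a point $\phi_{rjs}$ of the support with maximal $s$, since the prefactor does not vanish there. Thus $\mathcal U$ is constant, and it is zero by homogeneity. This is a contradiction.

Hence all $\mathcal W_m[V]$ are regular, for $\epsilon_1$ near $-\omega$. Derivatives in $V$ give $\varrho_r$ and show that the higher cumulants tend to zero. The formula for $Y_r$ follows, and (30) is the limit of (31). ∎

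**Lemma 7.** *Up to an additive constant, $\log F_r=-\varrho_r[\operatorname{th}(x-\cdot)]$. Consequently $Y_r=P_r^{[1]}/P_r^{[-1]}$, and the operator of Theorem 2 is (14). The series $J_0$ converges locally uniformly in (7).*

*Proof.* The minor $W_r$ is regular on the rows of the other inner columns, since $M_\alpha^{-1}$ does not change it. It is also regular on the rows $(r,j,n)$ with $n<0$. So $F_r$ has poles only at the $\phi_{rjs}$, modulo $\tilde\omega$.

In the same way, the coefficients of $\mathcal R_{r\pm1}$ are regular on the lines of column $r$. These operators are monic, so their quotient $(v-y_{r+1})(v-y_r)$ is regular there too. Its middle coefficient shows that the functions $P_r^{[1]}/P_r^{[-1]}$ satisfy (30).

Suppose that the two candidates for $\log F_r$ first differ, beyond constants, by $z^mf_r$. Then $D_r^{[-1]}(f_r^{[-2]}-f_r)$ is regular at all $\phi_{rjs}$. Taking a pole with maximal $s$ shows that $f_r$ has no poles. So $f_r$ is constant, which proves the identification.

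It follows that
$$z\partial_z\mathcal W=\sum_r\varrho_r[1]=-\frac1{2\pi b}\sum_r\log\frac{F_r(+\infty)}{F_r(-\infty)}.\tag{32}$$
Thus $\mathcal W$ and its derivatives in $a$ and $\nu$ converge for $|z|<2$.

It remains to treat $\partial_{\epsilon_1}$. In (17) and (20), replace the step $\omega$ by $-\epsilon_1$, keeping the $D_r$ fixed. At order $m$, both sides of (32) are rational in $e^{\pi b\epsilon_1}$. They agree at all Diophantine points of the unit circle, hence identically. At this order only the $\zeta_{rjk}$ with $|k|\le m$ matter. The system truncated in this way obeys the same estimates for $|\epsilon_1+\omega|\le cm^{-p-1}$. Cauchy's inequality gives $\partial_{\epsilon_1}\mathcal W_m=O(m^{p+1}2^{-m})$. ∎

**Theorem 5.** $\displaystyle\ -\frac1{2\pi i}\int^*I_0=\delta J_0.$

*Proof.* Let $\mathsf g(x)=x\operatorname{cth}x$. We need two identities:
$$\Upsilon''(\varphi)=-\frac1{2\pi i}\int_{\mathbb R}\operatorname{th}'(x-\varphi)\,(\log S)'(x)\,dx,\qquad \nabla\Upsilon'=\omega\,\mathsf g.\tag{33}$$
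The Fourier transform of $\operatorname{th}'=\nabla(\log S)''$ is $2\pi^2t/\sinh(\pi t/b)$. Hence the two sides of the first identity have the same second derivative, and both are $\pi b\varphi+o(1)$ at $+\infty$. The second identity follows from $\int\operatorname{th}'(x-\varphi)\operatorname{th}x\,dx=2\pi b\,\mathsf g'(\varphi)$ and the behaviour at $+\infty$.

Define distributions
$$\mathsf n_r[f]=\sum_jf(a_{rj})+\varrho_r[\nabla f'].$$
By Lemma 7,
$$\partial\log P_r=-2\pi i(\nu_r+\gamma_rx)+\mathsf n_r[(\log S)'(x-\cdot)],\qquad \delta\log Y_r=\delta\mathsf n_r[\log\operatorname{ch}(x-\cdot)].$$
The variation $\delta\mathsf n_r$ is a combination of differences $f'(\varphi_1)-f'(\varphi_2)$ and of higher derivatives of $f$. When all the points involved are real, the integrals in (29) are evaluated by (33). The integral $\int^*$ is precisely their analytic continuation in these points. No pinching occurs at our points, because $b^2$ is irrational. Thus $-\frac1{2\pi i}\int^*I_0=\delta\mathcal G$, where
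$$\mathcal G=\sum_{r\text{ inner}}\mathsf n_r[\Theta_r]+\frac12\sum_{r,r'}\mathsf n_r\otimes\mathsf n_{r'}\big[(\mathsf C_{rr'}\Upsilon)(\varphi-\varphi')\big].$$
By the second identity in (33), $\mathcal G=J^{\rm pert}+\omega\mathcal N$, with
$$\mathcal N=\sum_r\varrho_r[\mathsf f_r]+\frac12\sum_{r,r'}\varrho_r\otimes\varrho_{r'}\big[(\mathsf C_{rr'}\nabla\mathsf g')(\varphi-\varphi')\big],$$
$$\mathsf f_r(\varphi)=2\pi b(\hat\nu_r+\hat\gamma_r\varphi)+\sum_{r',j}(\mathsf C_{rr'}\mathsf g)(\varphi-a_{r'j}).$$

Now apply $\mathcal E+\epsilon_2\partial_{\epsilon_2}$ to the logarithm of (10). Apart from exponentials, each factor is a constant times $\operatorname{sh}t$, with $t$ linear in $a,\epsilon_1,\epsilon_2$, and it contributes $\pm\mathsf g(t)$. The deleted factors may be restored, since their contributions $\pm\mathsf g(0)$ cancel. At $\epsilon_1=-\omega$, after symmetrizing in the two boxes, we obtain
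$$-\sum_r\sum_{\phi\in\lambda_r}\big(\mathsf f_r(\phi-\tfrac{\tilde\omega}2)+O(\epsilon_2)\big)-\frac{\epsilon_2}2\sum_{r,r'}\sum_{\phi\in\lambda_r,\,\phi'\in\lambda_{r'}}\big((\mathsf C_{rr'}\nabla\mathsf g')(\phi-\phi')+O(\epsilon_2)\big).$$
The error terms are holomorphic in the box positions. Multiply by $\epsilon_2$ and average. Cauchy's formula reduces the double sum to products of single sums, so Lemma 6 gives $(\mathcal E-1)\mathcal W=-\mathcal N$. Hence $\mathcal G=J_0$. ∎

## 7. The sum over charges and the spectral equation

Let $\mathsf m(X)$ be the principal minor of $\mathsf{kc}$ on a finite set $X$ of rows, so that $\tau=\sum_X\mathsf m(X)$. It is a product of Cauchy determinants, one for each index $l$. It vanishes unless, in every column, $X$ has equally many rows with $n>0$ and with $n<0$. In that case
$$\mathsf m(X)=\pm\prod_{\alpha\in X}c_\alpha\prod_{\alpha<\beta}\mathfrak s(x_\alpha-x_\beta)^{C_{r_\alpha r_\beta}\operatorname{sgn}(n_\alpha n_\beta)},\qquad \mathfrak s(x)=\frac b\pi\sinh\frac{\pi x}b.\tag{34}$$
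Here $C_{rr}=2$, $C_{r,r\pm1}=-1$, and the other entries are zero. The *charge* of $X$ is the element of $\mathsf Q$ with $q_{rj}=\sum_{(r,j,n)\in X}\operatorname{sgn}n$.

Call a row *occupied* if it has $n>0$ and belongs to $X$, or has $n<0$ and does not. Put
$$f_{r,X}(x)=\prod_{\beta\in X}\mathfrak s(x-x_\beta)^{C_{rr_\beta}\operatorname{sgn}n_\beta}.$$
Let $X'$ arise by moving the occupation from $\alpha$ to an empty row $\alpha'$ of the same column $r$. Then (21) and (34) give
$$\frac{\mathsf m(X')}{\mathsf m(X)}=\frac{\theta_{\alpha'}\operatorname{lc}_{x_{\alpha'}}f_{r,X}}{\theta_\alpha\operatorname{lc}_{x_\alpha}f_{r,X}}\ \mathfrak s(x_{\alpha'}-x_\alpha)^{-2}.\tag{35}$$
To check the sign, regard the $x_\beta$ as independent variables. If $|X'|=|X|$, only one variable changes its value. If a pair is created or removed, the sign is fixed by the double pole $-\Omega(x)\Omega(-x)\sim x^{-2}$ at $x=x_{\alpha'}-x_\alpha\to0$.

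**Lemma 8.** *Let $X_q$ be the set whose occupied rows are those with $n<q_{rj}$. Write $\tilde Z(a)$ for $\tilde Z(\tilde\omega,-\tilde\omega-\omega)$ at the point $a$. Then $|\tilde Z-1|<1$ on the chamber, and*
$$\tau(a)=\sum_{q\in\mathsf Q}\mathsf m(X_q)\,\tilde Z(a+\tilde\omega q),\qquad \tau(a+\tilde\omega q)=\frac{\tau(a)}{\mathsf m(X_q)}.\tag{36}$$

*Proof.* Sets of charge zero correspond to families of partitions $\lambda$. Adding the box $(s,s')$ moves an occupation from $n$ to $n+1$, where $n+\frac12=s-s'$. In the dual theory we have $\epsilon_+=-\omega/2$, the box lies at $\phi\equiv a_{rj}+(s-s')\tilde\omega$ modulo $\omega$, and
$$\tilde\sigma^{[1]}(x)=\mathfrak s(x+\tilde\omega)\,\mathfrak s(x-\tilde\omega)/\mathfrak s(x)^2.$$
Multiplying (22) by $f_{r,X}(x+\tilde\omega)/f_{r,X}(x)$ therefore replaces each $\tilde D$ by $\tilde Y^\lambda$. So (35) becomes
$$\frac{\mathsf m(X')}{\mathsf m(X)}=\mathfrak s(\tilde\omega)^{-2}\operatorname{lc}_\phi\frac{\tilde Y^\lambda_{r-1}\tilde Y^\lambda_{r+1}}{(\tilde Y_r^{\lambda[1]})^2}.$$
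On the other hand, $\operatorname{Res}_\phi\tilde Y_r^{\lambda'[1]}=-\mathfrak s(\tilde\omega)^2\operatorname{lc}_\phi\tilde Y_r^{\lambda[1]}$. Hence (9) gives the same value for $\tilde Z_{\lambda'}/\tilde Z_\lambda$, and the minors of charge zero add up to $\tilde Z$.

These minors involve only ratios of $\theta_\alpha$ with the same $(r,j)$. Such ratios obey the bounds for real $a$ throughout the chamber. This gives $|\tilde Z-1|<1$.

Next replace $a$ by $a+\tilde\omega q$. The $K_l$ and the nodes are unchanged, and the rows are relabelled by $n\mapsto n-q_{rj}$. By the difference equation for $S$, the function $\Phi_r$ is multiplied by $f_{r,X_q}$ and a constant. For a given occupation, the right side of (35) is therefore unchanged. Any two occupations are connected by such moves, and $X_q$ becomes the empty set. So every minor is divided by $\mathsf m(X_q)$, which proves both formulas. ∎

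*Proof of Theorem 1.* Convergence was shown in Theorem 2 and Lemmas 7 and 8. The bounds are uniform, so these results extend by continuity to coinciding $\operatorname{Re}a_{rj}$.

Theorems 4 and 5 give $\delta\log\Xi=\delta(J_0+\log\tau)$ at generic real parameters. Both $\Xi(\kappa(a))$ and $\tau$ are continuous in the masses and nonzero at real points. So the identity holds at all real points. By analyticity,
$$\Xi(\kappa(a))=e^{A+J_0(a)}\tau(a)$$
on the whole chamber.

The left side is invariant under $a\mapsto a+\tilde\omega q$. The second formula in (36) then forces
$$\mathsf m(X_q)=\exp\big(J_0(a+\tilde\omega q)-J_0(a)\big).$$
Inserting this in the first formula gives (15). Absolute convergence is inherited from the expansion in minors. ∎

**Corollary (spectral equation).** *For $a$ in a chamber, $O(\kappa(a))$ has a nonzero kernel if and only if $\sum_{q\in\mathsf Q}e^{J(a+\tilde\omega q)}=0$.*

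**Remark 3.** The operator of [KS] gives a check of the conventions. Take $D_{\pm1}=1$, $D_0=\operatorname{ch}(x-a)\operatorname{ch}(x+a)$ and $\mu=2\pi ba$. Up to a constant, the polynomial part of $J$ is
$$\frac{2\mu^3}{3\pi\hbar}+\Big(\frac\pi{3\hbar}-\frac\hbar{12\pi}\Big)\mu.$$
The first worldsheet correction is $-e^{-4\pi\mu/\hbar}/\sin^2(2\pi^2/\hbar)$. Half of it comes from $\Upsilon$ and half from the one-box terms of $\tilde Z$. Both expressions agree with [GHM].
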